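# Spherical designs with $s$ distances have strength at most $9s/5+1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Delsarte, Goethals and Seidel proved that a spherical $t$-design with $s$ distances satisfies $t\le 2s$. Bannai and Bannai asked for a proof that, in dimensions $n\ge3$, there are no designs of large strength with $t$ close to $2s$. We settle this problem by proving $t\le 9s/5+1$ in every dimension $n\ge 3$. In particular, sharp configurations in these dimensions have strength at most $19$. A similar bound holds in projective spaces. The proof uses Krotov's distributions of perfect structures to show that the inner products are rational, and then counts them $3$-adically.

## 1. Introduction

A finite set $X\subset S^{n-1}$ is a *$t$-design* if every polynomial of degree at most $t$ has the same average on $X$ as on the sphere. Its *degree* $s$ is the number of different inner products between distinct points of $X$. We assume $n\ge3$, since regular polygons with $2s+1$ vertices have $t=2s$.

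**Previous results.**

- Delsarte, Goethals and Seidel [6] proved that $t\le2s$, and that $X$ carries an association scheme if $t\ge 2s-2$.
- Designs with $t\ge2s-1$ are called *sharp configurations*. They are optimal codes (Levenshtein [10]) and universally optimal (Cohn and Kumar [5]).
- Designs with $t=2s$, and antipodal designs with $t=2s-1$, are *tight*. Bannai and Damerell [2] proved that tight designs have $t\in\{1,2,3,4,5,7,11\}$. Hence $t\le 2s-1$ whenever $s\ge3$.
- Boyvalenkov, Nozaki and Safaei [3] proved that the inner products are rational if $t\ge2s-2$ and $s\ge3$, except for the icosahedron. Boyvalenkov and Safaei [4] showed by computer that designs with $(s,t)=(4,7)$ are tight for $n\le1000$.

Bannai and Bannai [1, §§1, 5] posed the problem of proving nonexistence for large $t$ when $t$ is close to $2s$, and in particular for antipodal designs with $t\ge2s-3$. The difficulty is uniformity in the dimension: comparing upper and lower bounds for $|X|$ gives nothing when $n$ is large relative to $s$. To my knowledge, no absolute bound on $t$ was known even for sharp configurations.

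**New results.**

**Theorem 1.** *Let $X$ be a $t$-design of degree $s$.*

1. *If $X\subset S^{n-1}$ with $n\ge3$, then $5t\le 9s+5$.*
2. *If moreover $X$ is antipodal, then $5t\le 9s+3$.*
3. *If $X$ lies in a real, complex, quaternionic or octonionic projective space of real dimension at least $2$, then $5t\le 9s+7$.*

**Corollary 2.** *Let $n\ge3$ and $r\ge 0$. A spherical design with $t\ge 2s-r$ has $s\le5r+5$ and $t\le 9r+10$. In particular:*

| Class of spherical designs | Degree | Strength |
|---|---|---|
| sharp configurations, $t\ge2s-1$ | $s\le10$ | $t\le19$ |
| $t\ge 2s-2$ | $s\le15$ | $t\le28$ |
| antipodal with $t\ge2s-3$ (by part 2) | $s\le18$ | $t\le33$ |

We do not claim that the constants are optimal, and we do not classify the designs below these bounds. The largest known strength in these classes is $11$, attained by the minimal vectors of the Leech lattice.

**Method and credit.** Following Krotov [9], who credits the notion to Avgustinovich, call a matrix $f$ a *perfect structure* over $A$ with parameters $S$ if $Af=fS$. The key idea of [9] is to study the *distribution* $g^{T}f$ of one perfect structure with respect to another. It satisfies
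$$Af=fS,\quad A^Tg=gR\quad\Longrightarrow\quad R^T(g^Tf)=(g^Tf)S, \tag{1}$$
since both sides equal $g^TAf$. This identity is then combined with a three-term recurrence.

Identity (1) needs no association scheme, so it remains available well below $t=2s-2$. In Section 3 we apply it to the harmonic projections of $X$ and their Galois conjugates. This extends the rationality theorem of [3] to the range $5t\ge 9s+3$. Galois conjugation of idempotents was used for schemes in [3, 11].

Section 4 turns the weight distribution of $X$ into electrostatic equations of Stieltjes type [14, §6.7]. Section 5 bounds the size of any solution of those equations in $\mathbb Q_3$. Local obstructions to rational zeros of related polynomials appear in [2, 12]. Our decomposition into discs and annuli is in the spirit of Stoll's uniform bounds [13].

## 2. Standard facts

We treat all the spaces of Theorem 1 together. On a projective space, write $\langle x,y\rangle=\cos(\pi\,\mathrm{dist}(x,y)/\mathrm{diam})$ and call this the inner product. Let $a\ge1$ be half the real dimension of the space. Put $b=a$ for spheres, and $b=\frac12,1,2,4$ for the four kinds of projective space. The following facts can be found in [5, 6, 8].

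For fixed $y$ and uniformly random $x$, the law $\mu$ of $u=\langle x,y\rangle$ has density proportional to $(1-u)^{a-1}(1+u)^{b-1}$ on $[-1,1]$.

Let $\phi_{l,1},\dots,\phi_{l,d_l}$ be a real orthonormal basis of the $l$-th space of harmonics. Then
$$\sum_j\phi_{l,j}(x)\phi_{l,j}(y)=G_l(\langle x,y\rangle),$$
where $G_l\in\mathbb Q[u]$ has degree $l$. The $G_l$ are orthogonal with respect to $\mu$. So they satisfy a three-term recurrence, and $G_l$ and $G_{l+1}$ have no common zero. The dimensions $d_l$ are strictly increasing, because $a\ge 1$ and
$$\frac{d_{l+1}}{d_l}=\frac{2l+a+b+1}{2l+a+b-1}\cdot\frac{l+a}{l+1}\cdot\frac{l+a+b-1}{l+b}>1 .$$

A set $X$ is a $t$-design if the harmonics with $1\le l\le t$ sum to zero on $X$. In that case the matrices $H_l=(\phi_{l,j}(x))_{x\in X,\,j}$ satisfy
$$H_k^TH_l=|X|\,\delta_{kl}I\qquad(k+l\le t), \tag{2}$$
and for every point $y$ and every polynomial $g$ of degree at most $t$,
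$$\sum_{x\in X}g(\langle x,y\rangle)=|X|\int g\,d\mu. \tag{3}$$

Let $\alpha_1,\dots,\alpha_s$ be the inner products between distinct points of $X$, and let $\alpha_0=1$. Equation (3) fails for $y\in X$ and $g=(1-u)\prod_{i\ge1}(u-\alpha_i)^2$. Hence, from now on, we may put
$$r=2s-t\ge0 .$$

## 3. Perfect structures and rationality

**Proposition 3.** *Suppose that $5t\ge9s+3$. Then every $\alpha_i$ is rational. Moreover, the number $k_i$ of points $x\in X$ with $\langle x,y\rangle=\alpha_i$ is positive and independent of $y\in X$.*

*Proof.* Let $A_i$ be the $0/1$ matrix of the relation $\langle x,y\rangle=\alpha_i$ on $X$. Let $\mathcal A$ be the complex span of $A_0,\dots,A_s$. It has dimension $s+1$ and need not be closed under multiplication. Put
$$E_l=\frac1{|X|}H_lH_l^T=\frac1{|X|}\sum_{i=0}^sG_l(\alpha_i)A_i .$$
By polynomial interpolation, $E_0,\dots,E_s$ is a basis of $\mathcal A$.

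Let $L=t-s$, so that $0\le L\le s$. By (2), $E_kE_l=\delta_{kl}E_l$ for $k\le s$ and $l\le L$. Thus for $l\le L$ the matrix $E_l$ is a symmetric idempotent of trace $d_l$. It is also a perfect structure with scalar parameters over every $A\in\mathcal A$:
$$AE_l=\lambda_l(A)E_l .$$
The case $l=0$ says that each $A_i$ has constant row sums. This proves the claim about $k_i$.

Let $\sigma$ be a field automorphism of $\mathbb C$, acting entrywise on matrices. It fixes every $A_i$, so it preserves $\mathcal A$. For $k\le L$, the matrix $E_k^\sigma\in\mathcal A$ is therefore a symmetric idempotent of trace $d_k$, and $AE_k^\sigma=\lambda'_k(A)E_k^\sigma$ for all $A\in\mathcal A$ and suitable scalars $\lambda_k'(A)$.

For $k,l\le L$, apply (1) to the distribution $D=(E_k^\sigma)^TE_l$. We get
$$\lambda'_k(A)D=\lambda_l(A)D\qquad(A\in\mathcal A).$$
Suppose that $D\neq0$, so that $\lambda'_k=\lambda_l$. Taking $A=E_l$ gives $E_lE_k^\sigma=E_k^\sigma$. Taking $A=E_k^\sigma$ gives $E_k^\sigma E_l=E_l$. Transposing shows that $E_k^\sigma=E_l$, and comparing traces gives $k=l$.

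Let $B=\{k\le L:E_k^\sigma\ne E_k\}$. We have shown that $E_0,\dots,E_L$ and the $E_k^\sigma$ with $k\in B$ are pairwise orthogonal nonzero idempotents in $\mathcal A$. They are linearly independent, so $|B|\le s-L=r$.

The hypothesis is equivalent to $L+1\ge4(r+1)$. Hence $\{0,\dots,L\}\setminus B$ contains four consecutive integers $l-1,l,l+1,l+2$. For these four indices $j$ and for each $\alpha=\alpha_i$, we have $G_j(\sigma\alpha)=G_j(\alpha)$. The three-term recurrence now gives
$$(\sigma\alpha-\alpha)G_l(\alpha)=(\sigma\alpha-\alpha)G_{l+1}(\alpha)=0 .$$
Therefore $\sigma\alpha=\alpha$. A complex number fixed by every automorphism of $\mathbb C$ is rational. ∎

## 4. The weight distribution as an equilibrium

Let $P$ be the set of those $\alpha_i$ that lie in $(-1,1)$. Put $\varepsilon=1$ if $-1$ is one of the $\alpha_i$, and $\varepsilon=0$ otherwise. Thus $|P|=s-\varepsilon$.

**Proposition 4.** *Suppose that $5t\ge9s+3$. There is a nonzero $\Theta\in\mathbb Q[u]$ of degree at most $r-\varepsilon$, with no zero in $P$, such that every $\alpha\in P$ satisfies*
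$$\sum_{\beta\in P\setminus\{\alpha\}}\frac2{\alpha-\beta}+\frac{a+1}{\alpha-1}+\frac{b+\varepsilon}{\alpha+1}-\frac{\Theta'(\alpha)}{\Theta(\alpha)}=0. \tag{4}$$

*Proof.* Put $\tau(u)=b(1-u)-a(1+u)$. Integration by parts gives
$$\int\big((1-u^2)g'+\tau g\big)\,d\mu=0$$
for every polynomial $g$. By (3), it follows that
$$\sum_{i=0}^sk_i\big((1-\alpha_i^2)g'(\alpha_i)+\tau(\alpha_i)g(\alpha_i)\big)=0\qquad(\deg g\le t-1). \tag{5}$$

Consider
$$\Psi(u)=\sum_{i=0}^sk_i\left(\frac{1-\alpha_i^2}{(u-\alpha_i)^2}+\frac{\tau(\alpha_i)}{u-\alpha_i}\right),$$
which lies in $\mathbb Q(u)$ by Proposition 3. The coefficient of $u^{-j-1}$ in its expansion at infinity is the left side of (5) for $g=u^j$. So $\Psi=O(u^{-t-1})$.

The function $\Psi$ has a double pole at each point of $P$ and a simple pole at $1$. It has a simple pole at $-1$ if $\varepsilon=1$, and no other poles. Hence
$$\Psi(u)=\frac{\Theta(u)}{(u-1)(u+1)^\varepsilon\prod_{\beta\in P}(u-\beta)^2}, \tag{6}$$
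where $\Theta\neq 0$ has no zero in $P$, and
$$\deg\Theta\le 2(s-\varepsilon)+1+\varepsilon-(t+1)=r-\varepsilon .$$

By the definition of $\Psi$, the logarithmic derivative of $(u-\alpha)^2\Psi(u)$ at $\alpha\in P$ is
$$\frac{\tau(\alpha)}{1-\alpha^2}=\frac a{\alpha-1}+\frac b{\alpha+1}.$$
Computing the same quantity from (6) gives (4). ∎

## 5. Equilibria over $\mathbb Q_3$

Let $K$ be an algebraic closure of $\mathbb Q_3$, with valuation $v$ normalized by $v(3)=1$. We write $x\equiv y\pmod{3^k}$ if $v(x-y)\ge k$, and $x\equiv y\pmod{\mathfrak m}$ if $v(x-y)>0$. We set $v(\infty)=-\infty$. In this section a point is *rational* if it lies in $\mathbb P^1(\mathbb Q_3)$.

Consider two disjoint finite sets:

- a set $P$ of rational points, called *particles*, each with charge $c(p)=2$;
- a Galois-stable set $Z\subset\mathbb P^1(K)$ of *sources*, with charges $c(z)\in\mathbb Z_3$.

Assume that the total charge is $2$. For each particle $\alpha$, the charges of the other points then sum to zero. So there is a unique differential with at most simple poles whose residues are these charges. We call the system an *equilibrium* if, for every particle $\alpha$, this differential vanishes at $\alpha$. In any coordinate in which $\alpha$ is finite, the condition reads
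$$\sum_{p\in (P\cup Z)\setminus\{\alpha,\infty\}}\frac{c(p)}{\alpha-p}=0. \tag{7}$$
In particular, we may change coordinates by any element of $\mathrm{PGL}_2(\mathbb Q_3)$.

**Theorem 5.** *Suppose that an equilibrium has at least three rational sources. Let $h$ be the number of rational sources with $c(z)\not\equiv-1\pmod9$. Then*
$$|P|\le5|Z|-8-h .$$

The proof occupies the rest of this section.

### 5.1. The skeleton

We use the Bruhat–Tits tree $T$ and its reduction map; see [7, §1]. The vertices of $T$ are the balls $q+3^k\mathbb Z_3$, where $q\in\mathbb Q_3$ and $k\in\mathbb Z$. We call $k$ the *level*. Each ball is joined to its three maximal proper sub-balls. The tree is $4$-regular, and its ends are the rational points.

The *axis* is the line from $\infty$ to $0$, with vertices $3^k\mathbb Z_3$. The group $\mathrm{PGL}_2(\mathbb Q_3)$ acts on $T$. It can move any oriented line with a chosen vertex to the axis with the vertex $\mathbb Z_3$.

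The reduction map $\pi$ sends each rational point to the corresponding end. For an irrational point $z$, choose $q\in\mathbb Q_3$ maximizing $v(z-q)$. Then $\pi(z)$ is the point of level $v(z-q)$ on the line from $\infty$ to $q$. It is a vertex or an interior point of an edge. The map $\pi$ commutes with $\mathrm{PGL}_2(\mathbb Q_3)$ and is constant on Galois orbits. The projection of $\pi(z)$ to the axis has level $v(z)$.

Deleting a vertex leaves four *branches*. We say that $p$ lies in a branch if $\pi(p)$ does. At the vertex $\mathbb Z_3$, the branches consist of the points with $p\equiv0,1,-1\pmod{\mathfrak m}$ and with $v(p)<0$, respectively.

Call a vertex *wild* if it equals $\pi(z)$ for an irrational source $z$. Call an edge *wild* if its interior contains such a point $\pi(z)$. Let there be $m$ rational sources, $g_1$ wild vertices and $g_2$ wild edges. Since $Z$ is Galois-stable,
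$$m+2g_1+2g_2\le|Z|. \tag{8}$$

Let $\Gamma$ be the smallest subtree that has all rational sources as ends and contains all wild vertices and wild edges. Degrees will be taken in $\Gamma$. The *nodes* of $\Gamma$ are its vertices of degree at least $3$, the wild vertices, and the endpoints of wild edges.

The nodes cut $\Gamma$ into wild edges and other pieces, which we call *arcs*. An arc is a path between two nodes or a ray from a node to a rational source. A branch at a vertex of $\Gamma$ is *free* if it does not meet $\Gamma$. Free branches contain no sources, and every particle lies in exactly one free branch.

### 5.2. Free branches

**Lemma 6.** *A free branch contains at most one particle.*

*Proof.* Choose the coordinate so that the branch is $\{v(u)>0\}$, and suppose that it contains at least two particles. Choose distinct particles $\alpha,\beta$ in it with $k=v(\alpha-\beta)\ge1$ maximal. Apply the map $u\mapsto(u-\alpha)/3^k$.

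Now $\mathbb Z_3$ contains two or three particles, which are distinct modulo $3$. Every other charged point $p$ has $v(p)\le-1$. Let $F(u)=\sum c(p)/(u-p)$, summed over those other points that are finite. For $u,u'\in\mathbb Z_3$,
$$F(u)\equiv0\pmod3,\qquad F(u)\equiv F(u')\pmod9 .$$

If there are two particles $u_1,u_2$ in $\mathbb Z_3$, then $2/(u_1-u_2)$ is a unit. This contradicts (7).

If there are three, put $y=u_1+u_2+u_3$. Then $y\equiv0$ and $\prod_{j\ne i}(u_i-u_j)\equiv-1\pmod3$. By (7),
$$F(u_i)=-\frac{2(3u_i-y)}{\prod_{j\ne i}(u_i-u_j)}\equiv 2(3u_i-y)\pmod 9 .$$
These three values are distinct modulo $9$, which is again a contradiction. ∎

### 5.3. Arcs

A particle is *on* an arc if its free branch starts at an interior vertex of the arc. Each interior vertex has two free branches. By Lemma 6 it carries no particle, one particle (a *single*), or two particles (a *pair*).

Orient the arc in either direction. Choose the coordinate so that its interior is the part of the axis with levels in $(\ell_0,\ell_1)$, where each $\ell_i$ is an integer or infinite. No source has valuation in this interval. The particles on the arc are exactly those whose valuation lies in it.

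Let $\alpha$ be a particle on the arc, with $v(\alpha)=j$. Summing over charged points, put
$$C_j=\sum_{v(p)>j}c(p),\qquad U_j=\sum_{v(p)>j}c(p)\,p,\qquad W_j=\sum_{v(p)<j,\ p\ne\infty}\frac{c(p)}p .$$
Every point in these sums has $|v(p)-j|\ge1$. Therefore
$$v(U_j)\ge j+1,\qquad v(W_j)\ge1-j .$$
Modulo $9$, the quotient $\alpha/(\alpha-p)$ equals $1+p/\alpha$ if $v(p)>j$, and $-\alpha/p$ if $v(p)<j$. Multiplying (7) by $\alpha$ thus gives
$$C_j+\left[\frac{2\alpha}{\alpha-\alpha'}\right]+\frac{U_j}\alpha-\alpha W_j\equiv0\pmod9. \tag{9}$$
The bracketed term is present only when $\alpha$ belongs to a pair $\{\alpha,\alpha'\}$.

For a single, reduce (9) modulo $3$. For a pair, add the two instances of (9). The members of a pair lie in different branches, so $v(\alpha+\alpha')\ge j+1$, and the terms involving $U_j$ and $W_j$ cancel modulo $9$. We obtain
$$\begin{array}{lll}
\text{single:}& C_j\equiv0\pmod3, & \sum_{v(p)\ge j}c(p)\equiv2\pmod 3;\\[3pt]
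\text{pair:}& C_j\equiv-1\pmod9, & \sum_{v(p)\ge j}c(p)\equiv3\pmod 9.
\end{array} \tag{10}$$

**Lemma 7.** *Along an arc, singles and pairs alternate, and there is at most one pair.*

*Proof.* If $i<j$ are consecutive occupied levels, then $C_i=\sum_{v(p)\ge j}c(p)$. By (10), they cannot both carry singles or both carry pairs. If three consecutive occupied levels carried a pair, a single and a pair, the lowest level $i$ would have $C_i\equiv3+2\not\equiv-1\pmod9$. ∎

Call a single *extra* if its arc also carries a pair. By Lemma 7, each arc has at most two particles that are not extra, and at most one extra on each side of its pair.

**Lemma 8.** *Let $\alpha$ be an extra. Then the end of the arc on the same side of the pair as $\alpha$ is a node. If this node is placed at level $\ell_0=0$, then*
$$W:=\sum_{v(p)\le0,\ p\ne\infty}\frac{c(p)}p\quad\text{is a unit.}$$
*Moreover, if a ray carries a pair, then its source has charge $\equiv-1\pmod9$.*

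*Proof.* Orient the arc so that $\alpha$ has level $j$ and the pair $\{\beta,\beta'\}$ has level $j'>j$. By (10), $C_j\equiv3\pmod9$. Also $U_j=2(\beta+\beta')+U_{j'}$ has valuation at least $j'+1\ge j+2$. So (9) gives
$$\alpha W_j\equiv3\pmod9 .$$
No charged point has valuation in $(\ell_0,j)$. If $\ell_0=-\infty$, then $W_j=0$, a contradiction. So this end is a node, and we may take $\ell_0=0$. Then $W_j=W$. Since $v(W)\ge0$ and $v(\alpha)\ge1$, the congruence forces $v(W)=0$.

On a ray, there is consequently no particle between a pair and the source. Place the source at $0$. Its charge is then the quantity $C_j$ of the pair, which is $-1$ modulo $9$. ∎

### 5.4. Nodes

Assign each extra to the node given by Lemma 8. Also assign to each node the particles in its own free branches, and call these its *leaves*. Each of the four branches at a node contains at most one particle assigned to that node.

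**Lemma 9.** *Let $w$ be a node that is not a wild vertex. If an extra is assigned to $w$, then:*

- *$w$ has no leaves and at most two extras;*
- *$\deg w\ge3$;*
- *$w$ is incident with a wild edge or with an arc that carries no particles.*

*Proof.* Every charged point lies in one of the four branches at $w$. Let $\alpha$ be any particle assigned to $w$. Choose the coordinate so that $w=\mathbb Z_3$ and $v(\alpha)>0$. If $\alpha$ is extra, use the coordinate of Lemma 8. Let $Q_0,Q_1,Q_{-1},Q_\infty$ be the total charges of the four branches.

We have $Q_0\equiv2\pmod3$, by Lemma 6 for a leaf and by (10) for an extra. The total charge is $2$, so $Q_1+Q_{-1}+Q_\infty\equiv0\pmod3$. These three residues are therefore all equal or all distinct. With $W$ defined as in Lemma 8,
$$W\equiv Q_1-Q_{-1}\pmod{\mathfrak m}.$$

If $\alpha$ is a leaf, then (7) gives $W\equiv0\pmod{\mathfrak m}$. So the multiset of branch charges modulo $3$ has the form $\{2,x,x,x\}$. If $\alpha$ is extra, then $W$ is a unit, and the multiset is $\{2,2,1,0\}$.

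The multiset does not depend on $\alpha$, and the two forms are incompatible. So if $w$ has an extra, it has no leaves. It has at most two extras, since each needs a branch of charge $2$ modulo $3$. Its free branches are empty and have charge $0$, so $\deg w\ge3$.

Finally, by (10), a branch that starts with an arc carrying particles has charge $2$ or $0$ modulo $3$. Hence the branch of charge $1$ starts with a wild edge or with an arc that carries no particles. ∎

### 5.5. Proof of Theorem 5

Define the *load* of a node to be the number of particles assigned to it. Define the load of an arc to be the number of its particles that are not extra. The loads sum to $|P|$.

Call a node *plain* if it is neither a wild vertex nor an endpoint of a wild edge. A plain node has degree at least $3$, so it has at most one leaf. For each plain node with two extras, move one unit of load to an incident arc that carries no particles. Such an arc exists by Lemma 9. An arc receives at most one unit from each end that is a node. After these moves:

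- every plain node has load at most $1$;
- every arc has load at most $2$;
- the ray to each of the $h$ exceptional sources has load at most $1$, by Lemmas 7 and 8.

Let $\nu$ be the number of nodes. Since $\Gamma$ is a tree with $m$ ends, there are $\nu-1+m-g_2$ arcs, and $\sum_w\deg w=2(\nu-1)+m$. Put
$$\eta(w)=8+\operatorname{load}(w)-3\deg w .$$
Then
$$|P|\le2(\nu-1+m-g_2)-h+\sum_w\operatorname{load}(w)=5m-8-h-2g_2+\sum_w\eta(w).$$

A plain node has $\eta\le0$. A wild vertex has load at most $4$ and degree at least $1$, so $\eta\le9$.

Every remaining node is an endpoint of a wild edge, and Lemma 9 applies to it. If it has degree $1$, its load is at most $3$ and $\eta\le8$. If it has degree at least $2$, its load is at most $2$ and $\eta\le4$. At most one endpoint of a wild edge has degree $1$.

Hence $\sum_w\eta(w)\le9g_1+12g_2$. By (8),
$$|P|\le5m+9g_1+10g_2-8-h\le5|Z|-8-h. \qquad ∎$$

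## 6. Proof of Theorem 1

If $5t<9s+3$, there is nothing to prove. Otherwise Propositions 3 and 4 apply.

Take the set $P\subset\mathbb Q$ of Section 4 as the particles. Take as sources $1$, $-1$, $\infty$ and the zeros of $\Theta$ in $K$. Give $1$ the charge $a+1$ and $-1$ the charge $b+\varepsilon$. Add the charge $-1$ at each zero of $\Theta$, counted with multiplicity. Finally choose $c(\infty)$ so that the total charge is $2$.

All charges lie in $\frac12\mathbb Z\subset\mathbb Z_3$, and (4) says that the system is an equilibrium. Since $|Z|\le3+r-\varepsilon$, Theorem 5 gives
$$s-\varepsilon\le5|Z|-8-h\le5r+7-5\varepsilon-h. \tag{11}$$
Substituting $r=2s-t$ yields $5t\le9s+7-4\varepsilon$. This proves parts 2 and 3, and also part 1 when $\varepsilon=1$.

It remains to treat a sphere with $\varepsilon=0$, where we must show that $s\le5r+5$. Suppose that $s\ge5r+6$. Then (11) forces $|Z|=r+3$. So $\Theta$ has $r$ simple zeros, all different from $\pm1$, and each has charge $-1$.

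Since $a=b$, we have $c(1)-c(-1)=1$. Thus at least one of the sources $\pm1$ is counted by $h$. Now (11) forces $h=1$ and $s=5r+6$.

So one of $\pm1$ has a charge $c\not\equiv-1\pmod9$, and the other $r+2$ sources have charge $\equiv-1\pmod9$. Summing all charges gives
$$2\equiv2(5r+6)-(r+2)+c\equiv1+c\pmod9 .$$
Hence $c\equiv1\pmod9$, and so $c(1)-c(-1)\equiv\pm2\pmod9$. This contradicts $c(1)-c(-1)=1$.

Therefore $s\le5r+5$, that is, $5t\le9s+5$. ∎

Corollary 2 follows by combining its lower bounds on $t$ with parts 1 and 2.
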